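\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\KK}{\mathbb K}\newcommand{\HH}{\mathbb H}\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sQ}{\mathsf Q}\newcommand{\sR}{\mathsf R}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
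\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Rad}{Rad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmalph}{Theorem}\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem{factrom}{Fact}\renewcommand{\thefactrom}{\Roman{factrom}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Symmetry breaking for complex orthogonal groups]{Symmetry breaking for irreducible representations of complex orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all irreducible admissible representations $\pi$ of $\SO(n+1,\CC)$ and $\tau$ of $\SO(n,\CC)$ we decide whether $\tau$ is a quotient of $\pi$. The answer is a finite condition on the intersection cohomology of Schubert varieties of the dual groups. No regularity, integrality or unitarity is assumed. We deduce that the multiplicity is one whenever the Langlands parameters satisfy an explicit two-dimensional interlacing condition. The converse holds outside an explicit exceptional position of the parameters, and in particular for every representation of the even orthogonal group when the representation of the odd one is spherical.
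\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Which irreducible representations of $H=\SO(n,\CC)$, $n\geq2$, are quotients of a given irreducible representation of $\SO(n+1,\CC)$? For finite-dimensional representations the answer is the classical interlacing rule. For infinite-dimensional ones, always taken to be smooth admissible Fr\'echet representations of moderate growth, two general facts are available.

\begin{factrom}[{Sun--Zhu \cite{SZ12}}]
If $\pi$ and $\tau$ are irreducible, then $\dim\Hom_H(\pi|_H,\tau)\leq1$.
\end{factrom}

\begin{factrom}[{Frahm \cite[Theorem B]{Fra17}}]\label{fact:Frahm}
If $\pi$ and $\tau$ are principal series representations, irreducible or not, then $\Hom_H(\pi|_H,\tau)\neq\{0\}$.
\end{factrom}

Hence irreducible principal series have multiplicity one, as Gross and Prasad conjectured \cite{GP92}. A general irreducible representation is only a quotient of a principal series, and the operators of Fact~\ref{fact:Frahm} need not descend to it. In this paper we decide when they do.

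\subsection*{Statement of the main results}

Put $G=\SO(n+1,\CC)\times\SO(n,\CC)$ and embed $H$ diagonally. Let $\ft$ be a Cartan subalgebra of $\fg$ and $\Lambda\subseteq\ft^*$ the character lattice. For $\lambda,\lambda'\in\ft^*$ with $\lambda-\lambda'\in\Lambda$, let $\pi(\lambda,\lambda')$ be the Langlands quotient attached to the character $z\mapsto z^\lambda\bar z^{\lambda'}$ of the maximal torus. These are all the irreducible representations of $G$, and the pair $(\lambda,\lambda')$ is unique up to the Weyl group \cite{Duf75}. We study
$$ m(\lambda,\lambda')=\dim\Hom_H(\pi(\lambda,\lambda'),\CC). $$
This is the branching multiplicity after a contragredient is taken in the second factor, an operation that does not affect any of the criteria below.

Write $G=G_1\times G_2$, with the two factors \emph{in either order}. Let $V$ and $W$ be the standard representations of the dual groups of $G_1$ and $G_2$. Both have even dimension; one is orthogonal and the other symplectic. Their weights $v$ and $w$ are linear forms on $\ft^*$. Let $W^+$ contain one weight of $W$ from each pair $\pm w$.

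In the dual group of $G_1$, let $\check G$ be the identity component of the centralizer of $\exp(2\pi i\lambda)$. Let $\check P$ and $\check P'$ be the parabolic subgroups of $\check G$ with the roots that are non-negative on $\lambda$ and on $\lambda'$, respectively. Put $X=\check G/\check P$, with base point $y$. Let $U(w)\subseteq V$ be the sum of the weight spaces with $(v+w)(\lambda)\in\half+\NN$, and define $U'(w)$ in the same way with $\lambda'$. The variety
$$ Y=\Big\{(g\check P,b): b\in\bigoplus_{w\in W^+}\big(gU(w)\cap U'(w)\big)\otimes w\Big\} $$
maps to $X$, and its fibres are vector spaces of varying dimension. Let $L$ be the direct image with compact supports of the constant sheaf on $Y$. Consider the following condition.
\begin{quote}
(C) For every $\check P'$-orbit $O\subseteq X$ not containing $y$, every morphism $L\to\IC(O)[j]$ is zero on the cohomology of the stalk at $y$.
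\end{quote}

\begin{thmalph}[see Section~\ref{sec:formula}]\label{thmA}
For all $(\lambda,\lambda')$ we have $m(\lambda,\lambda')=1$ if \textup{(C)} holds for both orderings of the factors of $G$, and $m(\lambda,\lambda')=0$ otherwise.
\end{thmalph}

Condition (C) is a divisibility statement in equivariant intersection cohomology. It is decided by a finite computation in linear algebra over $\mathbb Q$ (see Remark~\ref{rem:algorithm}).

Our second result turns (C) into inequalities. For weights $v,v'$ of $V$ we write $v+v'\succ0$ if $v+v'$ takes positive integer values at both $\lambda$ and $\lambda'$. We write $v+w\succ0$ if $v+w$ takes values in $\half+\NN$ at both. Let $S$ and $S'$ be sets of weights of $V$, with the numbers $v(\lambda)$, $v\in S$, congruent modulo $\ZZ$. We call $(S,S')$ \emph{linked} if there is a bijection $\sigma:S\to S'$ with $v+\sigma(v)\succ0$ for all $v\in S$. When $V$ is orthogonal we require in addition that $\sigma$ has no cycle of odd length, a fixed point being a cycle of length one. Put
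$$ N(S,S')=\#\{w: v+w\succ0\text{ and }v'-w\succ0\text{ for some }v\in S,\ v'\in S'\}. $$
The parameters \emph{interlace} if $\#S\leq N(S,S')$ for all linked pairs and both orderings of the factors. If each weight is drawn as the point of the plane given by its values at $\lambda$ and $\lambda'$, this asks for enough points of $W$ between $-S'$ and $S$.

Finally, let $a$ be a weight of the orthogonal one of the two spaces and $b$ a weight of the symplectic one. The pairs $\{\pm a\}$ and $\{\pm b\}$ form an \emph{exceptional couple} if, for one choice of the sign of $b$,
$$ (b\pm a)(\lambda)\in\half+\NN\qquad\text{and}\qquad(b\pm a)(\lambda')\in-\half-\NN . $$
Let $q(S,S')$ be the number of pairs $\{\pm w\}$ that form an exceptional couple with some pair $\{\pm v\}$ contained in $S$ or in $S'$.

\begin{thmalph}[see Sections~\ref{sec:lower} and \ref{sec:upper}]\label{thmB}
\leavevmode
\begin{enumerate}
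\item If the parameters interlace, then $m(\lambda,\lambda')=1$.
\item If $m(\lambda,\lambda')=1$, then $\#S\leq N(S,S')+q(S,S')$ for all linked pairs and both orderings.
\end{enumerate}
In particular, if there is no exceptional couple, then $m(\lambda,\lambda')=1$ if and only if the parameters interlace.
\end{thmalph}

The term $q(S,S')$ cannot be dropped (see Section~\ref{sec:example}). For parameters that satisfy the inequalities in (2) but do not interlace, Theorem~\ref{thmA} still determines the multiplicity, but we do not obtain a closed formula.

The proof runs as follows. We view representations as Harish-Chandra bimodules and compute the $H$-coinvariants of the projective ones, deformed in their parameters. These coinvariants form a free module, which is therefore determined by its localizations in codimension one. A rank one computation in Verma modules finds those localizations, and they agree with the localizations of $\Hom^\bullet(L,-)$ on the Soergel side. This gives Theorem~\ref{thmA}. The stalk of $L$ at $y$ is spanned by a Thom class. To prove Theorem~\ref{thmB} we either move this class onto a generic hypersurface, where Morse theory kills it, or detect it as an Euler class on a projective space.

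\subsection*{Applications}

An exceptional couple forces $b(\lambda)>0>b(\lambda')$. This cannot happen if the representation of the odd orthogonal group is spherical or finite-dimensional.

\begin{coralph}
Let the representation of the odd orthogonal group be spherical or finite-dimensional, and let that of the even orthogonal group be an arbitrary irreducible representation. Then the multiplicity is one if the parameters interlace, and zero otherwise.
\end{coralph}

The data in (C) only record signs, so Theorem~\ref{thmA} also gives a stability statement.

\begin{coralph}
The number $m(\lambda,\lambda')$ depends only on which coroots of $G$ are integral at $\lambda$, on which weights of $V\otimes W$ take values in $\half+\ZZ$ at $\lambda$, and on the signs of these linear forms at $\lambda$ and at $\lambda'$.
\end{coralph}

\subsection*{Relation to other work}

Frahm \cite{Fra17} constructs symmetry breaking operators for all strongly spherical pairs and leaves the singular parameters open. Chen \cite{Che21} proves the Archimedean Gross--Prasad conjecture for generic parameters. Kobayashi--Speh \cite{KS15} treat real orthogonal groups of rank one, and Kobayashi \cite{Kob26} studies the stability of multiplicities under translation. The closest result to ours in scope is Chan's branching law for all irreducible representations of $p$-adic general linear groups \cite{Cha22}. For parameters of Arthur type see the conjectures of Gan--Gross--Prasad \cite{GGP20} and the $p$-adic results of Chen--Chong--Wang \cite{CCW26}. The moment map in Section~\ref{sec:moment} is the one that appears in Yun's reformulation of relevance \cite[Section 4]{GGP20}.

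Several ideas are borrowed. The role of $V\otimes W$ is predicted by relative Langlands duality \cite{BZSV24}; see also \cite{BFT22}, and \cite{Sht26} for a geometric treatment of a $p$-adic period. Varieties like $Y$ underlie the Coulomb branches of \cite{BFN18} and Webster's work on Gelfand--Tsetlin modules \cite{Web19}. Comparing free modules in codimension one is the method of \cite{BF08,GR15}. Lemma~\ref{lem:rankone} is a Verma module form of the rank one functional equations in \cite{KMS03,Sak13}.

\subsection*{Structure of the paper}

Section~\ref{sec:structure} collects the structure theory. Section~\ref{sec:functionals} computes coinvariants of bimodules, and Section~\ref{sec:formula} proves Theorem~\ref{thmA}. Section~\ref{sec:moment} identifies interlacing with the dominance of two moment maps. The two parts of Theorem~\ref{thmB} are proved in Sections~\ref{sec:lower} and \ref{sec:upper}. Section~\ref{sec:example} treats an exceptional example.

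\subsection*{Notation} $\NN=\{0,1,2,\ldots\}$. The enveloping algebra of $\fg$ is $\cU$, and $\Delta(\lambda)$ is the Verma module with highest weight $\lambda-\rho$. Subscripts $1$ and $2$ refer to the factors of $G$. Sheaves have complex coefficients, and $\IC(O)$ is perverse.

\section{The structure of the pair}\label{sec:structure}

We describe the $H$-orbits on the flag variety of $G$ and compute the effect of a simple reflection on $\fh$-coinvariants of Verma modules (see Lemma~\ref{lem:rankone}).

\subsection{Coroots and colours}

Choose coordinates $c_1,\ldots,c_n$ on $\ft^*$ such that those of odd index are the standard coordinates for $\SO(n+1)$ and those of even index the standard coordinates for $\SO(n)$. Then $\Lambda=\ZZ^n$, with basis $e_1,\ldots,e_n$. The weights of $V\otimes W$ are $\pm\Xi^+$, where
$$ \Xi^+=\{c_i\pm c_j:i<j,\ j-i\text{ odd}\}. $$
We call $c_1-c_2,\ldots,c_{n-1}-c_n$ and $c_{n-1}+c_n$ the \emph{colours}. Each takes the value $\half$ at $\rho$. The simple coroots are $c_i-c_{i+2}$, $2c_{n-1}$ and, for $n\geq3$, $c_{n-2}+c_n$. Each of them is a sum $\alpha^\vee=\chi+\chi'$ of two colours, and
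\begin{equation}\label{eq:colours}
\chi(\alpha)=\chi'(\alpha)=1,\qquad\chi\circ s_\alpha=-\chi',\qquad s_\alpha\text{ permutes }\Xi^+\setminus\{\chi,\chi'\}.
\end{equation}
Let $\Lambda^+\subseteq\Lambda$ be the set where all colours are non-negative. By the classical branching rule, the irreducible $G$-module with highest weight $\omega\in\Lambda^+$ has a non-zero $H$-invariant linear form.

\subsection{Orbits}

The group $H$ has finitely many orbits on the flag variety $\cB$ of $G$, and $\dim H=\dim\cB$. We take the Borel subgroup $B$ in the open orbit, so that $\fg=\fh\oplus\fb$. An irreducible $G$-module is then generated over $\fh$ by its highest weight vector, so the invariant forms above do not vanish on that vector. Since $\Lambda^+$ generates $\Lambda$, the finite group $H\cap B$ is unipotent and hence trivial.

For $x\in\cB$ let $\ft_x\subseteq\ft$ be the image of $\fh\cap\fb_x$ in $\fb_x/[\fb_x,\fb_x]=\ft$.

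\begin{fact}[{\cite[Theorem 1.3]{Fra17}}]\label{fact:orbits}
If $x$ is not in the open orbit, then $\ft_x\neq\{0\}$.
\end{fact}

An element of $\fh$ has the same non-zero eigenvalues on $\CC^n$ and on $\CC^{n+1}$. Therefore
\begin{equation}\label{eq:eigen}
\text{the two components of an element of $\ft_x$ have the same non-zero entries, up to sign.}
\end{equation}
In particular $\ft_x$ contains no coroot.

\subsection{Verma modules}

For a $\fg$-module $M$ put $\HH(M)=M/\fh M$. A Verma module is free over $U(\fh)$ on its highest weight vector $v_\lambda$. Thus $\HH$ is exact on modules with a Verma flag, and $\HH(\Delta(\lambda))=\CC$ canonically.

\begin{lemma}\label{lem:rankone}
Let $\alpha$ be a simple root, $f$ a root vector for $-\alpha$, and $\chi$ one of the two colours of $\alpha$. There is a constant $\kappa\neq0$ with the following property. If $k=\alpha^\vee(\lambda)\in\NN$, the embedding $\Delta(s_\alpha\lambda)\to\Delta(\lambda)$, $v_{s_\alpha\lambda}\mapsto f^kv_\lambda$, induces on $\HH$ the scalar
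$$ r(\lambda)=\kappa^k\prod_{j=1}^k\big(\chi(\lambda)+\half-j\big)=\kappa^k\,\frac{\Gamma(\chi(\lambda)+\half)}{\Gamma(\chi(s_\alpha\lambda)+\half)}. $$
\end{lemma}

\begin{proof}
Let $\fp_\alpha=\fb+\CC f$. The line $\fh\cap\fp_\alpha$ is spanned by an element $Z\in f+\fb$. Choose a Borel subalgebra $\fb_x\subseteq\fp_\alpha$ containing $Z$, and let $Z_\ft$ be the image of $Z$ in $\ft$. The point $x$ is not in the open orbit, so $Z_\ft\neq0$ by Fact~\ref{fact:orbits}.

Suppose that $\omega\in\Lambda^+$ is killed by $\chi$ and $\chi'$. Its highest weight line is then $\fp_\alpha$-stable and carries a non-zero $H$-invariant form, so $\omega(Z_\ft)=0$. It follows that $Z_\ft=a\chi+b\chi'$, and \eqref{eq:eigen} forces $ab=0$. The conjugacy class of the semisimple part of $Z$ in the Levi factor contains $Z_\ft$ and $s_\alpha Z_\ft$. By \eqref{eq:colours} it therefore contains $-\kappa\chi$ for some $\kappa\neq0$.

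The space $\CC[f]v_\lambda$ is a free $\CC[Z]$-module on $v_\lambda$. Hence $f^kv_\lambda=p(Z)v_\lambda$, where $p$ is the characteristic polynomial of $Z$ on the $k$-dimensional quotient by $\CC[f]f^kv_\lambda$. As $Z\in\fh$, the scalar we want is $p(0)$. The weights of the quotient are $\lambda-\rho-j\alpha$ with $0\leq j<k$, which gives the formula.
\end{proof}

\section{Invariant functionals on bimodules}\label{sec:functionals}

We identify Harish-Chandra modules of $G$ with $\cU$-bimodules whose adjoint action integrates to $G$. The algebraic $H$-invariant functionals on such a bimodule $D$ form the dual of
$$ C(D)=D/(\fh D+D\fh). $$
The functor $C$ is right exact. In this section we compute it on universal principal series.

\subsection{Universal principal series}

Let $\cA=\CC[\ft^*]$, with generic point $\nu$. For $\mu\in\Lambda$ let $\Delta_\cA(\mu)$ be the universal Verma module with highest weight $\nu+\mu-\rho$. Let $D_\mu$ be the bimodule of $\cA$-linear maps $\Delta_\cA(0)\to\Delta_\cA(\mu)$ that are finite under the adjoint action. Put $\tilde\fg=\{(x,\xi)\in\cB\times\fg^*:\xi|_{\fn_x}=0\}$, with its natural map to $\ft^*$.

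\begin{fact}[{\cite[Sections 1 and 3]{GR15}, \cite{Bro93}}]\label{fact:GR}
We have $D_0=\cU\otimes_{Z(\fg)}\cA$, and $D_\mu$ is a weight space of the algebra of differential operators on the basic affine space of $G$. Let $\mu$ be antidominant. Then the line bundle $\cO(\mu)$ on $\tilde\fg$ has no higher cohomology, and the order filtration satisfies $\gr D_\mu=\Gamma(\tilde\fg,\cO(\mu))$. Moreover $D_\mu$ is generated over $D_0$ by its part of order zero, which is the irreducible $G$-module $E_\mu$ of lowest weight $\mu$.
\end{fact}

Since $H$ is reductive, $C(D)\simeq(D/\fh D)^H$. An element of this space is represented by $d\in D$ with $d\fh\subseteq\fh D$. It defines a map $\HH(M)\to\HH(D\otimes_\cU M)$, natural in $M$. Taking $M=\Delta_\cA(0)$ we obtain, for each finite-dimensional $G$-module $E$, an $\cA$-linear map
$$ \ev:C(E\otimes D_\mu)\to\HH(E\otimes\Delta_\cA(\mu))\simeq E\otimes\cA. $$

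\begin{proposition}\label{prop:free}
Let $\mu$ be antidominant. Then $C(E\otimes D_\mu)$ is a free $\cA$-module of rank $\dim E$. The determinant of $\ev$ is non-zero and has no factor of the form $\alpha^\vee-c$, with $\alpha^\vee$ a coroot and $c\in\CC$.
\end{proposition}

\begin{proof}
Bases of $\fh$ and $\ft$ give $\dim\cB+\dim\ft$ functions on $\tilde\fg$. Their common zero set is the union of the conormal bundles of the $H$-orbits in $\cB$, which has dimension $\dim\cB$. So they form a regular sequence. By Fact~\ref{fact:GR}, their Koszul complex on $\gr D_\mu$ computes the cohomology of $\cO(\mu)$ on the zero scheme. This vanishes in negative degrees, so the graded module $\gr D_\mu$ is free over $S(\fh)\otimes\cA$. Let $\mathcal Y\subseteq\tilde\fg$ be the zero scheme of $\fh$ alone. It follows that
$$ \gr C(E\otimes D_\mu)=\big(E\otimes\Gamma(\mathcal Y,\cO(\mu))\big)^H $$
and that this module is free over $\cA$.

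The part of $\mathcal Y$ over the open orbit is $H\times\ft^*$. The part over any other point $x$ maps into $\ft_x^\perp\subseteq\ft^*$. By Fact~\ref{fact:orbits} and \eqref{eq:eigen}, these are finitely many proper subspaces, and none of them is a hyperplane $\alpha^\vee=0$. The map $\gr\ev$ is restriction to the slice $\{1\}\times\ft^*$, so it is an isomorphism outside these subspaces. Hence the rank is $\dim E$, and $\det(\gr\ev)$ is non-zero and not divisible by any coroot. It is the leading term of $\det\ev$.
\end{proof}

\subsection{Reduction to one factor}

Write $\pi(\lambda,\lambda')=\pi_1\boxtimes\pi_2$. Choose the parameter in its Weyl group orbit so that $\mu=\lambda-\lambda'$ is antidominant. Let $J=J_1\boxtimes J_2$ be the fibre of $D_\mu$ at $\nu=\lambda'$.

\begin{corollary}\label{cor:reduction}
We have $m(\lambda,\lambda')\leq1$, with equality if and only if $C(\pi_1\boxtimes J_2)$ and $C(J_1\boxtimes\pi_2)$ are both non-zero.
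\end{corollary}

\begin{proof}
Let $I$ be the principal series with Langlands quotient $\pi(\lambda,\lambda')$. It is generated by its minimal $K$-type $E_\mu$ \cite{Duf75}. We first show that $J$ maps onto $I$. Put $I$ into the algebraic family $I_\nu$ of principal series obtained by varying $\nu$. The minimal $K$-type gives a map from $E_\mu\otimes D_0$ to this family. For generic $\nu$, the module $I_\nu$ is irreducible and isomorphic to the bimodule of finite maps $\Delta(\nu)\to\Delta(\nu+\mu)$, and it contains $E_\mu$ once. The family is torsion-free, so our map kills the kernel of the surjection $E_\mu\otimes D_0\to D_\mu$. Now specialize to $\nu=\lambda'$.

By Proposition~\ref{prop:free}, $J$ has exactly one invariant functional up to scalars. By Fact~\ref{fact:Frahm} it comes from a continuous functional on the smooth representation $I$. It therefore descends continuously to $\pi(\lambda,\lambda')$ as soon as it descends algebraically. The kernel of $J\to\pi_1\boxtimes\pi_2$ is the sum of the kernels of the maps to $\pi_1\boxtimes J_2$ and to $J_1\boxtimes\pi_2$, and the claim follows.
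\end{proof}

\subsection{Orders of vanishing}

Call a prime $\fp\subseteq\cA$ of height one \emph{regular} if it contains no $\alpha^\vee-c$. At such a prime, $E\otimes\Delta_\cA(0)$ splits as the sum of the modules $E^\mu\otimes\Delta_\cA(\mu)$, where $E^\mu$ is the weight space of $\mu$. Accordingly $E\otimes D_0$ splits as the sum of the $E^\mu\otimes D_\mu$. Thus for every $\mu\in\Lambda$ the map $\ev$ identifies $C(D_\mu)_\fp$ with an ideal $\fp^{o(\fp,\mu)}\cA_\fp$.

For a weight $\chi$ of $V\otimes W$ put $\epsilon_\chi(\fp,\mu)=1$ if $\fp=(\chi-c)$ with $c\in\half+\ZZ$ and $c<0<c+\chi(\mu)$. Put $\epsilon_\chi(\fp,\mu)=0$ otherwise.

\begin{proposition}\label{prop:orders}
For every regular $\fp$ and every $\mu\in\Lambda$ we have $o(\fp,\mu)=\sum_{\chi\in\Xi^+}\epsilon_\chi(\fp,\mu)$.
\end{proposition}

\begin{proof}
Write $\epsilon$ for the right-hand side, and $\delta=o-\epsilon$.

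\textbf{Step 1.} We show that $\delta$ is invariant under the Weyl group acting on $(\fp,\mu)$. Let $s=s_\alpha$ be a simple reflection, with colours $\chi,\chi'$. For $d\in C(E\otimes\cU)$ let $d_\mu(\nu)\in E^\mu$ be the components of $\ev(d)$. Take $\nu$ sufficiently dominant with $\alpha^\vee(\nu)\in\NN$, and tensor the embedding $\Delta(s\nu)\to\Delta(\nu)$ with $E$. The result is the sum of the embeddings $\Delta(s(\nu+\mu))\to\Delta(\nu+\mu)$, multiplied by matrices $T_\mu(\nu):E^{s\mu}\to E^\mu$. These are the dynamical Weyl group operators. They are rational functions of $\alpha^\vee(\nu)$ and generically invertible \cite{EV02}. The naturality of $d$ and Lemma~\ref{lem:rankone} give
$$ d_\mu(\nu)=\frac{r(\nu+\mu)}{r(\nu)}\,T_\mu(\nu)\,d_{s\mu}(s\nu), $$
and by Zariski density this is an identity of rational functions. The order of $\Gamma(\chi(\nu+\mu)+\half)/\Gamma(\chi(\nu)+\half)$ at $\fp$ is $\epsilon_\chi-\epsilon_{-\chi}$. Using \eqref{eq:colours} twice, we get
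$$ o(\fp,\mu)-o(s\fp,s\mu)=\epsilon_\chi-\epsilon_{-\chi}+\epsilon_{\chi'}-\epsilon_{-\chi'}=\epsilon(\fp,\mu)-\epsilon(s\fp,s\mu). $$

\textbf{Step 2.} We show that $\delta\geq0$. This is clear if $\epsilon(\fp,\mu)=0$. If $\epsilon(\fp,\mu)\neq0$, apply the longest Weyl group element $w_0$. It maps $\Xi^+$ to $-\Xi^+$, so $\epsilon(w_0\fp,w_0\mu)=0$, and Step 1 applies.

\textbf{Step 3.} We show that $\delta\leq0$. Let $\mu\in-\Lambda^+$. Then $E_\mu$ has an $H$-fixed vector with non-zero lowest weight component. It gives an element of $C(D_\mu)$ on which $\ev$ is a non-zero constant. So $o=\epsilon=0$ for these $\mu$. By Step 1, $\delta$ vanishes for
$$ \mu=\pm e_i\quad\text{and}\quad\mu=\pm e_i\pm e_j\qquad(i\text{ odd},\ j\text{ even}). $$
Composition of maps between Verma modules shows that $o$ is subadditive along paths in $\Lambda$, the prime being translated along the path. The function $\epsilon$ is additive along such a path, provided that $\chi$ is monotone on it in the case $\fp=(\chi-c)$ with $\chi\in\Xi^+$. Every $\mu$ can be reached by a monotone path with the steps above. Indeed, if $\chi=\pm c_i\pm c_j$ with $i$ odd, the steps killed by $\chi$ generate $\Lambda\cap\ker\chi$, and $\chi(e_i)=\pm1$.
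\end{proof}

\section{The multiplicity formula}\label{sec:formula}

We fix an ordering of the factors. By Corollary~\ref{cor:reduction}, Theorem~\ref{thmA} follows from the next result.

\begin{theorem}\label{thm:onesided}
We have $C(\pi_1\boxtimes J_2)\neq\{0\}$ if and only if \textup{(C)} holds.
\end{theorem}

We keep $\mu_2=\lambda_2-\lambda_2'$ antidominant. We choose the parameter of $\pi_1$ so that $\lambda_1'$ is dominant for the integral roots and $\lambda_1$ is antidominant for the roots vanishing on $\lambda_1'$. Write $\nu=\lambda'+\zeta$ and let $R$ be the completion of $\cA$ at $\zeta=0$, with maximal ideal $\fm$ and fraction field $\KK$. We identify $R$ with the completion of $H_T^\bullet(\mathrm{pt})$, where $T$ is the dual torus of $G$. The $T$-fixed points of $X$ correspond to the weights $x$ in the orbit of $\lambda_1$ under the integral Weyl group. We write $\chi(x)$ for $\chi(x,\lambda_2)$.

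\subsection{Projective bimodules}

Let $\cO_R$ be the deformed category $\cO$ of $\fg_1$, with Verma modules $\Delta_R(x)$ and their projective covers $P(x)$. For a projective $P$, the module $P\otimes\KK$ is a sum of Verma modules. Every linear functor applied to it splits accordingly into \emph{$x$-components}. We use the following known results.

\begin{fact}[{\cite{BG80,Soe90,Soe92,Fie03,Fie08,BM01,Gin91}}]\label{fact:Soergel}
\leavevmode
\begin{enumerate}
\item Tensoring with $\Delta_R(\lambda_1')$ is fully faithful on the direct summands of the projective bimodules $E\otimes\cU_1\otimes_{Z(\fg_1)}R$. The indecomposable summands are the projective covers of the $\pi(x,\lambda_1')$, with $x$ antidominant for the roots vanishing on $\lambda_1'$, and they are sent to the $P(x)$.
\item In the block of $\lambda_1$, the additive category generated by these $P(x)$ is equivalent to the one generated by the sheaves $\IC(\check P'x)$ on $X$, with morphisms $\Hom^\bullet_T\otimes R$. Soergel's functor $\Hom(P(x_{\min}),-)$, where $x_{\min}$ is the antidominant weight of the block, corresponds to $H_T^\bullet(X,-)\otimes R$. The $x$-components correspond to the localizations at the fixed points.
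\item Let $\fp\subseteq R$ be a prime of height one. If $\fp$ contains no integral coroot of $G_1$, then $P_\fp$ is a sum of Verma modules. If $\fp=(\alpha^\vee)$, it is a sum of Verma modules and of modules
$$ \{(m^+,m^-)\in\Delta_{R_\fp}(x)\oplus\Delta_{R_\fp}(s_\alpha x):m^+\equiv\iota(m^-)\bmod\fp\}, $$
where $\alpha^\vee(x)>0$ and $\iota$ is an embedding of the Verma modules over the residue field.
\end{enumerate}
\end{fact}

We identify such a bimodule $P$ with its image in $\cO_R$, and write $F_P$ for the corresponding complex on $X$. Put
$$ \cC(P)=C(P\boxtimes D_{\mu_2}),\qquad\HH(P)=\HH(P\boxtimes\Delta_R(\lambda_2)), $$
with the second factor extended to $R$ and tensor products taken over $R$. By Proposition~\ref{prop:free}, $\cC(P)$ is a free $R$-module, and $\ev$ embeds it naturally in $\HH(P)$.

Let $\psi$ be a non-degenerate character of the opposite nilradical $\bar\fn_1$ of $\fg_1$, and let $\Wh(P)$ be the space of $(\bar\fn_1,\psi)$-coinvariants. This functor is also exact on Verma flags, and it is canonically equal to $R$ on each Verma module. Modulo $\fm$ it is isomorphic to Soergel's functor \cite{Bac97}. Lifting the isomorphism and applying Nakayama's lemma, we get $\Wh(P)\simeq H_T^\bullet(X,F_P)\otimes R$.

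\subsection{Comparison with Whittaker coinvariants}

Let $\cP$ be the set of weights $v+w$ with $w\in W^+$. For each fixed point $x$ put
$$ n_x=\prod\big\{\chi\in\cP:\chi(\lambda')\in\half+\NN,\ \chi(x)\in-\half-\NN\big\}\ \in R. $$
Define a submodule $\Wh_n(P)\subseteq\Wh(P)$ by the following condition. At each prime $(\chi)$ with $\chi\in\cP$, where $\Wh(P)$ is the sum of its $x$-components, the $x$-component must be divisible by $n_x$.

\begin{proposition}\label{prop:lattice}
For a suitable $\psi$ there is a natural isomorphism $\cC(P)\simeq\Wh_n(P)$.
\end{proposition}

\begin{proof}
For $\eta\in\ft^*$ put $\gamma(\eta)=\prod_{\chi\in\Xi^+\cap\cP}\Gamma(\chi(\eta)+\half)$. The set $\cP$ is stable under the Weyl group of $G_1$, and it contains exactly one colour of each simple root $\alpha$ of $G_1$. Apply Lemma~\ref{lem:rankone} to that colour and put $\psi(f)=\kappa$. By \eqref{eq:colours}, the embedding $\iota:\Delta(s_\alpha\eta)\to\Delta(\eta)$ satisfies
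\begin{equation}\label{eq:gamma}
\HH(\iota)=\Wh(\iota)\,\gamma(\eta)/\gamma(s_\alpha\eta),\qquad\Wh(\iota)\neq0.
\end{equation}
We claim that \eqref{eq:gamma} holds for every positive root $\alpha$ of $G_1$ at the generic point of each hyperplane $\alpha^\vee(\eta)=k$, $k\geq1$. Both sides are rational functions on the hyperplane. So it suffices to treat $\eta_1$ integral and $\eta_2$ generic. Then $\Delta(\eta)$ and $\Delta(s_\alpha\eta)$ embed in the dominant Verma module of their orbit by chains of simple reflections. Embeddings are unique up to scalars, so the claim follows from the simple case.

Identify $\HH(P)\otimes\KK$ with $\Wh(P)\otimes\KK$ by multiplying the $x$-component by the rational function
$$ \gamma_x=\gamma\big((\lambda_1',\lambda_2)+\zeta\big)\big/\gamma\big((x,\lambda_2)+\zeta\big). $$
Let $\fp\subseteq R$ be a prime of height one that is not generated by a weight of $V\otimes W$. Then the $\gamma_x$ are units at $\fp$, and $\ev$ is an isomorphism at $\fp$ by Propositions~\ref{prop:free} and \ref{prop:orders}. On the second kind of module in Fact~\ref{fact:Soergel}~(3), the functors $\HH$ and $\Wh$ give the pairs satisfying $m^+\equiv\HH(\iota)m^-$ and $m^+\equiv\Wh(\iota)m^-$, respectively. By \eqref{eq:gamma} these correspond under our identification. Hence $\cC(P)_\fp=\Wh(P)_\fp$.

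Now let $\fp=(\chi)$ with $\chi\in\Xi^+$. If $\chi(\lambda')\notin\half+\ZZ$, the same equality holds. Otherwise let $\theta$ and $\theta_x$ be the indicators of $\chi(\lambda')<0$ and $\chi(x)<0$. By Proposition~\ref{prop:orders}, the $x$-component of $\cC(P)_\fp$ in $\HH(P)_\fp$ has order $\theta(1-\theta_x)$. If $\chi\notin\cP$, then $\gamma_x$ is a unit and $\theta(1-\theta_x)$ is the order of $n_x$. If $\chi\in\cP$, then $\gamma_x$ has order $\theta_x$ plus a constant independent of $x$. In that case
$$ \theta(1-\theta_x)+\theta_x=\theta+(1-\theta)\theta_x, $$
and $(1-\theta)\theta_x$ is the order of $n_x$.

So after multiplication by one fixed product of powers of the $\chi$, the modules $\cC(P)$ and $\Wh_n(P)$ have the same localizations in height one. Each of them is the intersection of these localizations.
\end{proof}

\subsection{The complex $L$}

The $\check P'$-orbits in $X$ are simply connected and have only even cohomology. Over an orbit $O$ the variety $Y$ is a vector bundle, so $L|_O$ is a constant sheaf in an even degree. The sheaves $\IC(O)$ are parity complexes. Let $F$ and $F'$ be sums of shifts of them. The usual parity argument \cite[Proposition 2.6 and Corollary 2.9]{JMW14} shows that $\Hom_T^\bullet(L,F)$ and $\Hom_T^\bullet(F',F)$ are free over $H_T^\bullet(\mathrm{pt})$. It also shows that they reduce modulo $\fm$ to the non-equivariant groups, and that restriction to an open union of orbits is surjective.

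\begin{proposition}\label{prop:geometric}
There is a natural isomorphism $\Hom_T^\bullet(L,F_P)\otimes R\simeq\Wh_n(P)$.
\end{proposition}

\begin{proof}
The variety $Y$ is closed in $X\times Y'$, where $Y'=\bigoplus_{w\in W^+}U'(w)\otimes w$. This gives a morphism $\CC_X[-2\dim Y']\to L$, and hence a map from $\Hom_T^\bullet(L,F)$ to $H_T^\bullet(X,F)$. The stabilizer in $T$ of a point of $(X\times Y')\setminus Y$ lies in the kernel of some $\chi\in\cP$. By the localization theorem, the map becomes an isomorphism once these $\chi$ are inverted.

No $\chi\in\cP$ is proportional to a root of $\check G$. So at the prime $(\chi)$ both sides are sums over the fixed points $x$. At $x$ the map is multiplication by the Euler class of $Y'/Y_x$, which is $n_x$. The source is free, so these localizations determine it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Let $O_y=\check P'y$ and $I=\IC(O_y)$. The simple bimodule $\pi_1$ is the quotient of its projective cover by the images of all non-invertible maps from indecomposable projectives. By right exactness and Propositions~\ref{prop:lattice} and \ref{prop:geometric},
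$$ C(\pi_1\boxtimes J_2)\simeq\Hom^\bullet(L,I)/\Rad. $$
Here $\Rad$ is spanned by the composites $L\to\IC(O)[i]\to I[j]$ whose second map is not invertible. Let $\varepsilon:\Hom^\bullet(L,I)\to\CC$ record the map on the cohomology of the stalk at $y$.

For each orbit $O$, extend an isomorphism of $L|_O$ with a shift of $\CC_O$ to a morphism $\sigma_O$ from $L$ to a shift of $\IC(O)$. We claim that
$$ \Hom^\bullet(L,I)=\sum_{O\subseteq\overline{O_y}}\Hom^\bullet(\IC(O),I)\circ\sigma_O. $$
Suppose that $\varphi$ vanishes on an open union of orbits $\Omega$, and that $\Omega\cup O$ is open. On $\Omega\cup O$ the morphism $\varphi$ factors through $L|_O$, hence through $\sigma_O$. The second factor extends to all of $X$ by parity. Subtract this composite and continue with the next orbit. This proves the claim.

Consequently $\Hom^\bullet(L,I)=\CC\sigma_{O_y}+(\Rad\cap\ker\varepsilon)$, and $\varepsilon(\sigma_{O_y})\neq0$. So the quotient is non-zero if and only if $\varepsilon(\Rad)=0$. Non-invertible endomorphisms of $I$ vanish on the stalk at $y$, so (C) implies $\varepsilon(\Rad)=0$. Conversely, the restriction of $\IC(O)$ to $O_y$ is a sum of shifted constant sheaves. By parity, every linear form on its stalk at $y$ is therefore induced by an element of $\Hom^\bullet(\IC(O),I)$. Thus a failure of (C) gives an element of $\Rad$ on which $\varepsilon\neq0$.
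\end{proof}

\begin{remark}\label{rem:algorithm}
Let $\IC(O)_x$ denote the equivariant stalk at $x$, a free module. By Proposition~\ref{prop:geometric}, (C) says the following for every $O\neq O_y$:
$$ \text{if }f\in H_T^\bullet(X,\IC(O))\text{ and }f_x\in n_x\IC(O)_x\text{ for all }x,\quad\text{then }f_y\in\fm\,n_y\IC(O)_y. $$
Only finitely many degrees matter. All the modules involved are produced from the Bruhat graph by the algorithm of Braden--MacPherson \cite{BM01}.
\end{remark}

\section{Interlacing and the moment map}\label{sec:moment}

For every weight $w$ of $W$, let $V(w)\subseteq V$ be the sum of the weight spaces with $v+w\succ0$. Put $\cM=\bigoplus_wV(w)\otimes w$. We identify the Lie algebra of the dual group of $G_1$ with the skew or symmetric tensors in $V\otimes V$, according as $V$ is orthogonal or symplectic. Let $\fu_V$ be the subspace of tensors $\xi$ with $\xi_{vv'}=0$ unless $v+v'\succ0$. In weight bases with $\langle w,-w\rangle=\pm1$, the moment map is
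$$ \Phi_V:\cM\to\fu_V,\qquad\sum_wa_w\otimes w\mapsto\sum_w\langle w,-w\rangle\,a_w\otimes a_{-w}. $$
The map $\Phi_W:\cM\to\fu_W$ is defined symmetrically. The purpose of this section is to prove the following result, in which the dimensions of $V$ and $W$ may be arbitrary even numbers.

\begin{theorem}\label{thm:dominant}
If the parameters interlace, then $\Phi_V$ and $\Phi_W$ are dominant.
\end{theorem}

Let $W(S,S')$ be the set counted by $N(S,S')$. It consists of the $w$ such that $S$ meets $V(w)$ and $S'$ meets $V(-w)$.

\begin{lemma}\label{lem:minor}
Let $\#S=\#S'$, with the numbers $v(\lambda)$, $v\in S$, congruent modulo $\ZZ$. Then $(S,S')$ is linked if and only if the minor $\det(\xi_{vv'})_{v\in S,v'\in S'}$ is not identically zero on $\fu_V$.
\end{lemma}

\begin{proof}
A bijection $S\to S'$ consists of paths from $S\setminus S'$ to $S'\setminus S$ and of cycles in $S\cap S'$. Two bijections give the same monomial exactly when they differ by reversing cycles. Reversing a cycle changes the sign of the term exactly when $\xi$ is skew and the cycle has odd length.
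\end{proof}

Fix $m=\sum a_w\otimes w\in\cM$ with coordinates that are algebraically independent over $\mathbb Q$. An \emph{obstruction} is a pair $(u,u')$ of linear forms on $V$, with supports $S$ and $S'$, such that $u\otimes u'$ is non-zero on $\fu_V$ and
$$ u(a_w)=u'(a_{-w})=0\qquad\text{for all }w\in W(S,S'). $$
We also require that the $v(\lambda)$, $v\in S$, are congruent modulo $\ZZ$.

\begin{lemma}\label{lem:obstruction}
If there is an obstruction, then $\#S>N(S,S')$ for some linked pair.
\end{lemma}

\begin{proof}
Choose an obstruction with $\#S+\#S'$ minimal, and put $N=N(S,S')$. Consider the forms supported in $S$ that kill $a_w$ for all $w\in W(S,S')$. If this space had dimension at least two, it would be spanned by forms of smaller support, and one of them would give a smaller obstruction. So it is the line $\CC u$.

Each of the $N$ equations is non-trivial on $S$, and their coefficients are algebraically independent. Since $u$ has full support, the solution determined by $\#S-1$ of the equations cannot satisfy a further one. Hence $\#S=N+1$, and likewise $\#S'=N+1$.

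The $(S,S')$-submatrix of $\Phi_V(m)$ is a product of two matrices of rank $N$, of sizes $(N+1)\times N$ and $N\times(N+1)$. So it has rank $N$, with kernels spanned by $u$ and $u'$. The differential of its determinant is therefore a non-zero multiple of $u\otimes u'$, which does not vanish on $\fu_V$. Now apply Lemma~\ref{lem:minor}.
\end{proof}

\begin{lemma}\label{lem:Koszul}
If $\Phi_W$ is dominant and $\Phi_V$ is not, then there is an obstruction.
\end{lemma}

\begin{proof}
View $m$ as a map $\sB:W\to V$ and let $\sA=\sB^\dagger:V\to W$ be its adjoint. Up to sign, $\Phi_V=\sB\sA$ and $\Phi_W=\sA\sB$. Split $V\oplus W$ into blocks. A block consists of the $v$ with $v(\lambda)$ in a given class $c+\ZZ$ and the $w$ with $w(\lambda)\in c+\half+\ZZ$. All maps below preserve blocks. Each block is filtered by the values at $\lambda$, and again by the values at $\lambda'$. Let $F_1$ and $F_2$ be the spaces of maps that weakly increase these values, respectively. Then $\cM$ is the space of maps $W\to V$ in $F_1\cap F_2$.

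Since $\Phi_V$ is not dominant, some $\eta$ in the Lie algebra is non-zero on $\fu_V$ and kills the image of $d\Phi_V$ at $m$, for the trace pairing. The second condition means that $\eta\sB=X_1+X_2$ with $X_i\in F_i$. Taking adjoints gives $\sA\eta=Y_1+Y_2$ with $Y_i=-X_i^\dagger\in F_i$. The element
$$ \sA X_1-Y_1\sB=-(\sA X_2-Y_2\sB) $$
strictly increases both values, so it lies in $\fu_W$. Up to sign it is the derivative of $\Phi_W$ in the direction $X_1$. As $d\Phi_W$ maps $\cM$ onto $\fu_W$, we can add an element of $\cM$ to $X_1$ and subtract it from $X_2$ so that $\sA X_i=Y_i\sB$.

Now $f_i=(X_i,Y_i)$ is a chain map from $[W\xrightarrow{\sB}V]$ to $[V\xrightarrow{\sA}W]$ that respects the $i$-th filtration. Moreover $f_1+f_2=\partial\eta$, where $\partial\eta=(\eta\sB,\sA\eta)$. We claim that $\eta$ is a sum of maps $\eta'$ of rank one, each supported on one block, with $\partial\eta'\in F_1+F_2$. We work in one block. For each filtration separately, each of the two complexes has adapted bases in which its differential is a partial permutation matrix. In particular its cohomology is a filtered direct summand.

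The map $h$ induced by $f_1$ on cohomology is also induced by $-f_2$, so it respects both filtrations. Two filtrations can be split simultaneously. Hence $h$ is a sum of maps of rank one that respect both. Consider such a map $e\otimes\phi:\ker\sB\to\ker\sA$. Extend $\phi$ to forms $\phi_i$ on $W$ with $e\otimes\phi_i\in F_i$. Then $\phi_1-\phi_2=\phi'\sB$ for some $\phi'$, and
$$ \partial(e\otimes\phi')=(e\otimes\phi_1,0)-(e\otimes\phi_2,0). $$
Subtracting $e\otimes\phi'$ from $\eta$ removes this summand from $h$. Maps between the cokernels are removed by the dual construction.

We may thus assume that $h=0$. Then each $f_i$ is null-homotopic, so $\eta=\eta_1+\eta_2$ with $\partial\eta_i\in F_i$. In the adapted bases, every matrix entry of $\partial\eta_i$ is zero or a single entry of $\eta_i$. So $\eta_i$ is a combination of matrix units $\eta'$ with $\partial\eta'\in F_i$. This proves the claim.

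One of the summands $\eta'$ is non-zero on $\fu_V$. Write it as a bilinear form $u\otimes u'$. The condition $\partial\eta'\in F_1+F_2$ says that $u(a_w)\,u'|_{V(-w)}=0$ and $u'(a_{-w})\,u|_{V(w)}=0$ for all $w$. So $(u,u')$ is an obstruction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dominant}]
We use induction on $\dim V+\dim W$. Choose a weight of $V\oplus W$ at which the real part of the value at $\lambda$ is maximal. By symmetry we may assume that it is a weight $v$ of $V$. Then no $w$ satisfies $w-v\succ0$. So deleting $\pm v$ does not change the image of $\Phi_W$, and it preserves all the interlacing inequalities. By induction $\Phi_W$ is dominant. By Lemmas~\ref{lem:obstruction} and \ref{lem:Koszul}, $\Phi_V$ is dominant too.
\end{proof}

\section{Lower multiplicity bounds -- Supports of Thom classes}\label{sec:lower}

We give a criterion for (C) and deduce Theorem~\ref{thmB}~(1).

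\subsection{Local equations}

Fix $w\in W^+$. The weights with $(v+w)(\lambda)\in\half+\ZZ$ span a $\check G$-stable subspace
$$ V_{++}\oplus V_{+-}\oplus V_{-+}\oplus V_{--}, $$
where the subscripts are the signs of $v+w$ at $\lambda$ and at $\lambda'$. Thus $U(w)=V_{++}\oplus V_{+-}$ and $U'(w)=V_{++}\oplus V_{-+}$. Also $V_{++}=V(w)$, and $V_{--}$ is dual to $V(-w)$. Let $g\in\check G$ be near the identity and let $b\in U'(w)$ have component $b_0$ in $V_{++}$. The equation $(gb)_{-+}=0$ determines $b$ linearly in terms of $b_0$. The remaining condition for $gb\in U(w)$ is
$$ A_w(g)b_0:=(gb)_{--}=0. $$
So over a Zariski neighbourhood $X^\circ$ of $y$, the projection $b\mapsto b_0$ embeds $Y$ as a closed subvariety of $X^\circ\times Y_y$. Its fibre over $g^{-1}y$ is the kernel of $A(g)=\bigoplus_wA_w(g)$. The Thom class of the trivial bundle restricts to a class $\vartheta\in H^\bullet(X^\circ,L)$, which spans the stalk of $L$ at $y$.

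Let $\bar\fu$ be spanned by the roots of $\check G$ that are negative at both $\lambda$ and $\lambda'$. Then $\cN=\exp(\bar\fu)y$ is a transversal slice to $O_y$, and $T_y^*\cN=\fu_V$. For $b\in Y_y$ put $\cN_b=\{x\in\cN\cap X^\circ:(x,b)\in Y\}$.

\subsection{The criterion}

\begin{proposition}\label{prop:support}
Suppose that every $\xi$ in a Zariski dense subset of $\fu_V$ is the differential at $y$ of a holomorphic function vanishing on some $\cN_b$. Then \textup{(C)} holds. This is the case if $\Phi_V$ is dominant.
\end{proposition}

\begin{proof}
Let $O\neq O_y$ and $F=\IC(O)|_\cN[-\dim O_y]$. Then $F$ is perverse, and its stalk at $y$ lies in negative degrees. Suppose that a morphism from $L$ to a shift of $\IC(O)$ sends $\vartheta$ to a non-zero class $\vartheta'\in H^i(F)_y$. Then $i<0$.

The Thom class is the class of any constant section $x\mapsto(x,b)$. So on $\cN$ the class $\vartheta$, and with it $\vartheta'$, lifts to cohomology with supports in $\cN_b$. Choose $b$ and a function $h$ vanishing on $\cN_b$ such that $dh_y$ is non-degenerate for a Whitney stratification adapted to $F$. Then $\vartheta'$ lifts to $H^i_{\{\operatorname{Re}h\geq0\}}(F)_y$. This is a normal Morse group of a perverse sheaf at a point stratum, so it vanishes for $i\neq0$ \cite[Part II, Section 6.A]{GM88}. We have reached a contradiction.

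For the last statement take $m=\sum a_w\otimes w\in\cM$ and put $b=(a_w)_{w\in W^+}$. The function
$$ h(\exp(-\eta)y)=\sum_{w\in W^+}\langle w,-w\rangle\,\langle a_{-w},A_w(\exp\eta)a_w\rangle $$
vanishes on $\cN_b$. Since $A_w(\exp\eta)a_w=(\eta a_w)_{--}+O(\eta^2)$, its differential is a fixed non-zero multiple of $\Phi_V(m)$.
\end{proof}

Together with Theorems~\ref{thmA} and \ref{thm:dominant}, this proves Theorem~\ref{thmB}~(1).

\section{Upper multiplicity bounds -- Euler classes}\label{sec:upper}

By Theorem~\ref{thmA}, part (2) of Theorem~\ref{thmB} is a consequence of the following result.

\begin{theorem}\label{thm:upper}
If $(S,S')$ is linked and $\#S>N(S,S')+q(S,S')$, then \textup{(C)} fails.
\end{theorem}

The rest of this section contains the proof. We construct a family of points of $X$ on which $\vartheta$ becomes a non-zero Euler class.

\subsection{A family of Cayley transforms}

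By Lemma~\ref{lem:minor} there is $\xi\in\fu_V$ whose $(S,S')$-submatrix is invertible. Let $u$ and $u'$ range over the linear forms on $V$ supported in $S$ and $S'$. Let $u^\sharp$ and $u'^\sharp$ be the dual vectors, which are supported in $-S$ and $-S'$. Put
$$ \sQ=\begin{pmatrix}u\\u'\end{pmatrix}:V\to\CC^2,\qquad\sR=(u'^\sharp,\mp u^\sharp):\CC^2\to V,\qquad\eta=\sR\sQ, $$
with the upper sign if $V$ is orthogonal. Then $\eta$ lies in the Lie algebra of $\check G$, and its pairing with $\xi$ is a non-zero multiple of $\xi(u,u')$. Let
$$ Z_0=\{(u,u'):\xi(u,u')=1\}/\CC^\times,\qquad c\cdot(u,u')=(cu,c^{-1}u'). $$
The projection to $u$ makes $Z_0$ an affine bundle over $\PP^{\#S-1}$. On a small Zariski neighbourhood $Z$ of $Z_0\times\{0\}$ in $Z_0\times\CC$ define
$$ g=(1+\tfrac t2\eta)(1-\tfrac t2\eta)^{-1}=1+t\sR(1-\tfrac t2\sQ\sR)^{-1}\sQ,\qquad f:Z\to X^\circ,\quad f=g^{-1}y. $$

\begin{lemma}\label{lem:rank}
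The subvariety $Z\times_XY\subseteq Z\times Y_y$ contains the zero set of a section of $\mathcal E$, where $\mathcal E$ is a sum of at most $N(S,S')+q(S,S')$ line bundles $\cO(\pm1)$ pulled back from $\PP^{\#S-1}$.
\end{lemma}

\begin{proof}
Fix $w\in W^+$. Solving $(gb)_{-+}=0$ gives
$$ A_w(g)b_0=t\sR_{--}k,\qquad k=\begin{pmatrix}k_1\\k_2\end{pmatrix}=(1+tD)^{-1}\sQ b_0,\qquad D=\sQ\sR_{-+}-\half\sQ\sR. $$
Each of $u(b_0)$, $u'(b_0)$, $k_1$ and $k_2$ has weight $\pm1$ under $\CC^\times$, so it is a section of $\cO(\pm1)$. We count how many of them must vanish to force $A_w(g)b_0=0$. Note that $w\in W(S,S')$ exactly when neither $u|_{V_{++}}$ nor $u'^\sharp_{--}$ is identically zero. The same holds for $-w$ with $u$ and $u'$ exchanged.

The two equations $u(b_0)=u'(b_0)=0$ always suffice. Suppose that $-w\notin W(S,S')$. If $u'|_{V_{++}}=0$, the single equation $u(b_0)=0$ suffices. If $u^\sharp_{--}=0$, the single equation $k_1=0$ suffices. The case $w\notin W(S,S')$ is symmetric.

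Suppose finally that neither $w$ nor $-w$ lies in $W(S,S')$ and that $A_w(g)$ is not identically zero. Up to exchanging $S$ and $S'$, we then have $u'|_{V_{++}}=0$ and $u'^\sharp_{--}=0$, while $S$ meets both $V(w)$ and $V(-w)$. Now $A_w(g)$ is a multiple of
$$ D_{21}=u'(u'^\sharp_{-+})-\half u'(u'^\sharp)=\pm\half\sum_{v\in S'\cap(-S')}\varepsilon_v\langle v,-v\rangle\,u'(v)u'(-v). $$
Here every $v$ in the sum lies in $V_{-+}$ or in $V_{+-}$, and $\varepsilon_v=1$ or $-1$ accordingly. If $V$ is orthogonal, the terms for $v$ and $-v$ cancel unless $\varepsilon_v=\varepsilon_{-v}$. If $V$ is symplectic, they cancel unless $\varepsilon_v=-\varepsilon_{-v}$. In both cases a surviving term means that $\{\pm v\}$ and $\{\pm w\}$ form an exceptional couple. So the one equation needed for $w$ is counted by $q(S,S')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Let $r<\#S$ be the rank of $\mathcal E$. The localized top Chern class of the section in Lemma~\ref{lem:rank} is an algebraic cycle class $\mathfrak c$ on $Z\times_XY$. By base change, Borel--Moore classes on $Z\times_XY$ are the same as morphisms from $f^*L$ to shifts of $\CC_Z$. The image of $\mathfrak c$ in $Z\times Y_y$ is $c_r(\mathcal E)$. Hence the corresponding morphism sends $\vartheta$ to $c_r(\mathcal E)\in H^{2r}(Z)$.

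Choose a continuous section of $Z_0\to\PP^{\#S-1}$ over a linear subspace $\PP^r$. For small $t\neq0$ it gives a compact cycle $\Sigma_t\subseteq Z$, and $c_r(\mathcal E)$ takes the value $\pm1$ on it. The set $f(\Sigma_t)$ tends to $y$ as $t\to0$. It misses $O_y$ for small $t\neq0$, because $\xi$ is conormal to $O_y$ and $\xi(u,u')=1$.

Consider the map $\check P'\times Z\to X$, $(p,z)\mapsto pf(z)$. By equivariant completion and resolution of singularities, it extends to a projective $\check P'$-equivariant map $\bar f:\bar Z\to X$ with $\bar Z$ smooth. Since $Y$ is $\check P'$-equivariant, $\check P'\times\mathfrak c$ is a cycle on $(\check P'\times Z)\times_XY$. Its closure defines a morphism $\varphi$ from $L$ to a shift of $\bar f_*\CC_{\bar Z}$. By the decomposition theorem, the target is a sum of shifts of the sheaves $\IC(O)$.

Let $\Omega$ be a small ball around $y$, so that cohomology over $\Omega$ computes the stalks at $y$ and $\Omega\cap\overline{O_y}\subseteq O_y$. The class $\varphi(\vartheta)\in H^\bullet(\bar f^{-1}\Omega)$ takes the value $\pm1$ on $\{1\}\times\Sigma_t$. The classes coming from summands $\IC(O_y)$ vanish over $\Omega\setminus O_y$, and therefore on this cycle. So the component of $\varphi$ in some summand $\IC(O)[j]$ with $O\neq O_y$ is non-zero on the stalk at $y$.\qed

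\section{An example: $(\SO(6,\CC),\SO(5,\CC))$}\label{sec:example}

We show that the interlacing inequalities can fail when there is an exceptional couple. Let $V$ be the orthogonal space, with weights $\pm v_1,\pm v_2,\pm v_3$, and let $W$ have weights $\pm w_1,\pm w_2$. Take their values at $(\lambda,\lambda')$ to be
$$ v_1,v_2:\ (1,1),\qquad v_3:\ (0,0),\qquad w_1:\ (\half,\half),\qquad w_2:\ (\half,-\half). $$
The pair $S=\{v_1,v_2\}$, $S'=\{v_3,-v_3\}$ is linked, and $W(S,S')=\{-w_1\}$. So the parameters do not interlace. The pairs $\{\pm v_3\}$ and $\{\pm w_2\}$ form an exceptional couple. We claim that $m(\lambda,\lambda')=1$.

The space $\fu_W$ is the line of weight $2w_1$, and $\Phi_W$ is non-zero. So (C) holds for the factor $\SO(5,\CC)$ by Proposition~\ref{prop:support}.

For the factor $\SO(6,\CC)$, the variety $X$ consists of the isotropic planes $\Pi\subseteq V$, and $y$ is the plane $\Pi_0$ spanned by $v_1$ and $v_2$. Take $W^+=\{w_1,w_2\}$. The fibre of $Y$ over $\Pi$ is $(\Pi^\perp\cap\Pi_0^\perp)\oplus(\Pi^\perp\cap\Pi_0)$. A generic element of $\fu_V$ is
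$$ \xi=v_1\wedge p_1+v_2\wedge p_2,\qquad p_1,p_2\in\Pi_0^\perp, $$
with $p_2$ not isotropic. Put $b=(p_2,v_1)$. If $\Pi\in\cN_b$, then $\Pi+\CC v_1$ is an isotropic subspace of the non-degenerate five-dimensional space $p_2^\perp$. This forces $v_1\in\Pi$. Thus $v_1\in\Pi$ and $\Pi\perp p_2$ on $\cN_b$. The differentials at $y$ of these equations span $v_1\wedge\Pi_0^\perp+\Pi_0\wedge p_2$, which contains $\xi$. So (C) holds by Proposition~\ref{prop:support}, and Theorem~\ref{thmA} gives $m(\lambda,\lambda')=1$.

\end{document}
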